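\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{assR}{Assumption (R)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Op}{\mathcal{T}}
\newcommand{\Heis}{\mathrm{H}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Sharp $L^p$ multipliers on groups of constant rank]{Sharp $L^p$ spectral multipliers on Heisenberg--Reiter groups and other groups of constant rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Martini proved a multiplier theorem of order $s>d/2$, where $d$ is the topological dimension, for certain sublaplacians on a class of $2$-step groups that includes the Heisenberg--Reiter groups. We show that the sharp $p$-dependent condition $s>d(1/p-1/2)$ suffices for $L^p$ boundedness in an explicit range $1<p\le p_*$, with weak type $(1,1)$ at $p=1$. This holds for every homogeneous sublaplacian on every $2$-step group whose commutator forms have constant rank, and on direct products of such groups. Always $p_*\ge6/5$. On all Heisenberg--Reiter groups, $p_*$ is the Stein--Tomas exponent of the first layer.
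\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a $2$-step stratified group whose layers have dimensions $n$ and $m$. Its topological and homogeneous dimensions are $d=n+m$ and $Q=n+2m$. Let $L$ be a homogeneous sublaplacian on $G$. We measure the smoothness of a bounded Borel function $F$ by
\[
\|F\|_{MW_2^s}=\sup_{t>0}\|F(t\,\cdot)\,\zeta\|_{W_2^s},
\]
where $\zeta\in C_c^\infty(]0,\infty[)$ is fixed and nonzero. Christ \cite{Ch91} and Mauceri and Meda \cite{MaMe} showed that $F(L)$ is of weak type $(1,1)$ if this norm is finite for some $s>Q/2$. On Heisenberg groups $s>d/2$ is enough, by M\"uller and Stein \cite{MSt} and Hebisch \cite{He}. Martini \cite{M15} reached the order $d/2$ under a hypothesis, called (A) there, which requires the commutator forms to have constant rank and to split into blocks compatible with $L$. Other cases are treated in \cite{M12,MM13,MM14}. Some hypothesis is needed, since Yang \cite{Y} has found $2$-step groups on which the order $d/2$ is insufficient.

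For a single exponent $p\in\,]1,2[$, the condition $s\ge d(1/p-1/2)$ is necessary \cite{MMG}, and one asks whether the strict inequality is sufficient. This cannot be obtained by interpolating with $p=2$, where $s>1/2$ is still needed. On $\R^n$ it is true for $p\le 2(n+1)/(n+3)$, as a consequence of the Stein--Tomas theorem \cite{Fe,Ch85,Se}, but the analogue of that theorem fails on Heisenberg groups \cite{Mu}. Niedorf \cite{N1,N2} obtained the range $p\le2(m+1)/(m+3)$ on groups of Heisenberg type and, apart from a few dimensions, on M\'etivier groups; see also \cite{Si}. M\"uller, Niedorf, Seeger and Stovall \cite{MNSS} obtained $p\le 2(n+2)/(n+5)$ on Heisenberg groups.

The groups that motivated \cite{M15} have degenerate commutator forms, and for them the closest earlier work is \cite{N3}. It assumes (A), and also that the rank of the forms is at least $m-1$; it yields some $p>1$ only if the rank exceeds $m-1$. In particular it gives no $p>1$ on the free group $N_{3,2}$, or on the Heisenberg--Reiter groups with large centre.

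Recall that the Heisenberg--Reiter group $\Heis_{r,m}$ has first layer $\R^{m\times r}\times\R^r$, second layer $\R^m$, and bracket $[(X,Y),(X',Y')]=XY'-X'Y$. For these groups our result is the following.

\begin{thm}\label{thm:HR}
Let $r,m\ge1$, $n=(m+1)r$ and $d=n+m$. Let $L$ be any homogeneous sublaplacian on $\Heis_{r,m}$. Suppose that
\[
1\le p\le\frac{2(n+1)}{n+3},\qquad s>d\Big(\frac1p-\frac12\Big),\qquad \|F\|_{MW_2^s}<\infty .
\]
Then $F(L)$ is of weak type $(1,1)$ if $p=1$, and is bounded on $L^p$ and $L^{p'}$ if $p>1$.
\end{thm}

The order $d(1/p-1/2)$ cannot be lowered \cite{MMG}. Theorem~\ref{thm:HR} is a case of Theorem~\ref{thm:main} below, which assumes only constant rank. That theorem contains the main result of \cite{M15} as a case of its endpoint $p=1$, and gives the sharp order in a nontrivial range of $p$ for every group considered there. We do not claim that the ranges of $p$ are optimal; see the end of \S\ref{s:last}.

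As in \cite{MM13,M15}, we decompose dyadically in the central frequency, and as in \cite{N3} we decompose further into sectors. Each piece has a kernel concentrated on an approximate subgroup (\S\ref{s:loc}). It also satisfies an $L^p\to L^2$ estimate, with a controlled loss, at the Stein--Tomas exponent of the first layer (\S\ref{s:res}). The Fefferman--Stein argument \cite{Fe} would now bound each piece, but adding these bounds is too wasteful when $m$ is large. We use instead a weighted inequality in which only the measure of the \emph{union} of the approximate subgroups appears (\S\ref{s:sum}). When the forms have kernels that do not fill the first layer, this union is small enough to pay for part or all of the loss.

\section{The general setting}

Write the Lie algebra of $G$ as $\fv\oplus\fz$, with $[\fv,\fv]=\fz\neq0$ and $\fz$ central. We allow $\fv$ to contain central vectors. In exponential coordinates,
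\[
(x,u)(x',u')=(x+x',u+u'+[x,x']/2).
\]
The sublaplacian $L=-\sum_j X_j^2$ corresponds to the inner product on $\fv$ for which the $X_j$ are orthonormal. For $\eta\in\fz^*$, the skewadjoint map $J_\eta$ is given by $J_\eta x\cdot x'=\eta([x,x'])$. We identify $\fz$ and $\fz^*$ with $\R^m$ in such a way that $\|J_\eta\|\le|\eta|/4$.

\begin{assR}
The maps $J_\eta$, $\eta\ne0$, all have the same rank $2r$.
\end{assR}

This is implied by Assumption (A) of \cite{M15}. Under (R), consider the semialgebraic cone $\V=\bigcup_{\eta\ne0}\ker J_\eta$, and put
\begin{equation}\label{eq:par}
\begin{gathered}
k=n-2r,\qquad c=n-\dim\V,\qquad \kappa=\min\{1,c/r\},\\
\nu=\kappa n+(1-\kappa)(k+1),\qquad p_*=\frac{2(\nu+1)}{\nu+3}.
\end{gathered}
\end{equation}
Neither (R) nor these numbers depend on the inner product. We have $\nu=n$ whenever $c\ge r$, in particular when $k=0$. Hence $2\le\nu\le n$ and $p_*\ge6/5$ in all cases.

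\begin{thm}\label{thm:main}
Suppose that $G$ satisfies (R), and let $L$ be any homogeneous sublaplacian on $G$. Let $1\le p\le p_*$.
\begin{enumerate}
\item[(i)] If $\|F\|_{MW_2^s}<\infty$ for some $s>d(1/p-1/2)$, then $F(L)$ is of weak type $(1,1)$ if $p=1$, and is bounded on $L^p$ and $L^{p'}$ if $p>1$.
\item[(ii)] If $\delta>d(1/p-1/2)-1/2$, then the Bochner--Riesz means $(1-tL)_+^\delta$, $t>0$, are uniformly bounded on $L^p$ and $L^{p'}$.
\end{enumerate}
\end{thm}

Throughout we write $\gamma=1/p-1/2$. Thus $p=p_*$ means $\gamma=1/(\nu+1)$, and $d\gamma\ge1$ for $p\le p_*$. The main estimate is the following.

\begin{prp}\label{prp:main}
Under (R), if $1\le p\le p_*$, $s>d\gamma$ and $\supp F\subseteq[1/2,2]$, then $\|F(L)\|_{p\to p}\lesssim\|F\|_{W_2^s}$.
\end{prp}

Let $\K_A$ denote the convolution kernel of a left-invariant operator $A$, and $|g|$ the Carnot--Carath\'eodory norm of $g\in G$. We use two known facts. If $F$ is a Schwartz function, so is $\K_{F(L)}$ \cite{Hu}. If $\supp F\subseteq[1/2,2]$, then by \cite[Lemma 1.2]{MaMe} and the Cauchy--Schwarz inequality
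\begin{equation}\label{eq:crude}
\int_G|\K_{F(L)}(g)|\,|g|\,dg\lesssim\|F\|_{W_2^{Q/2+2}}.
\end{equation}
The passage from one scale to all scales is of a standard kind (cf.\ \cite{COSY}). We include it in the form needed here.

\begin{lem}\label{lem:scales}
Let $1\le p<2$ and $s>s_0>1/2$. Suppose that $\|F(L)\|_{p\to p}\lesssim\|F\|_{W_2^{s_0}}$ whenever $\supp F\subseteq[1/2,2]$. Then $\|F(L)\|_{L^p\to L^{p,\infty}}\lesssim\|F\|_{MW_2^s}$ for all $F$.
\end{lem}

\begin{proof}
Let $\|F\|_{MW_2^s}=1$. Write $F=\sum_jF_j(2^j\cdot)$ on $]0,\infty[$, where $\supp F_j\subseteq[3/5,9/5]$ and $\|F_j\|_{W_2^s}\lesssim1$. By a limiting argument we may assume that the sum is finite. Take $\psi\in C_c^\infty(]0,\infty[)$ equal to $1$ on $[1/2,2]$. Interpolation between $p=1$ and $p=2$ gives
\begin{equation}\label{eq:lp}
\Big\|\sum_j\psi(2^jL)f_j\Big\|_p^p\lesssim\sum_j\|f_j\|_p^p .
\end{equation}
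Let $f=f_0+\sum_Bb_B$ be the Calder\'on--Zygmund decomposition in $L^p$ at height $\alpha$ \cite[Ch.~I]{St}. The $b_B$ have mean zero and disjoint supports contained in balls $B$, and
\[
\|b_B\|_p^p\lesssim\alpha^p|B|,\qquad \sum_B|B|\lesssim\alpha^{-p}\|f\|_p^p,\qquad \|f_0\|_2^2\lesssim\alpha^{2-p}\|f\|_p^p.
\]
The $L^2$ bound takes care of $f_0$. Let $b_h$ be the sum of the $b_B$ with radius in $]2^{(h-1)/2},2^{h/2}]$. We must estimate $\sum_{l}\sum_jF_j(2^jL)b_{j+l}$ off $\bigcup 2B$.

If $l\le0$, cancellation and Young's inequality give $\|\psi(2^jL)b_{j+l}\|_p\lesssim2^{l/2}\|b_{j+l}\|_p$, since $\K_{\psi(L)}$ is a Schwartz function. By the hypothesis, dilation invariance and \eqref{eq:lp}, the sum over $j$ has $L^p$ norm $\lesssim2^{l/2}\|f\|_p$.

If $l>0$, let $\epsilon=1/(2Q+8)$. Truncate $\widehat F_j$ smoothly at $2^{\epsilon l}$ and multiply by a fixed cutoff. This splits $F_j$ as $F_{j,l}^0+F_{j,l}^1$, with both terms supported in $[1/2,2]$ and
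\[
\|F^0_{j,l}\|_{W_2^{Q/2+2}}\lesssim2^{l/4},\qquad\|F^1_{j,l}\|_{W_2^{s_0}}\lesssim2^{-\epsilon(s-s_0)l}.
\]
By \eqref{eq:lp}, the terms $F^1_{j,l}$ contribute $O(\|f\|_p)$ in $L^p$. By \eqref{eq:crude}, the terms $F_{j,l}^0$ contribute, in $L^1$ off $\bigcup2B$, at most a constant times
\[
\sum_{l>0}2^{-l/2+l/4}\sum_B\|b_B\|_1\lesssim\alpha^{1-p}\|f\|_p^p.
\]
Chebyshev's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, given Proposition~\ref{prp:main}]
For $p=1$, part (i) follows from Lemma~\ref{lem:scales}. For $p>1$, apply the lemma at an exponent slightly smaller than $p$, and use Marcinkiewicz interpolation and duality. For (ii) we may take $t=1$. On $[0,\infty[$, the function $(1-\lambda)_+^\delta$ is the sum of a Schwartz function and a function supported in $[1/2,1]$ that lies in $W_2^s$ for all $s<\delta+1/2$.
\end{proof}

\section{Localization of the kernels}\label{s:loc}

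Let $\U=-i\nabla_u$. The operators $L$ and $\U$ have a joint functional calculus. Let $b_j=b_j(\eta)$ be the positive eigenvalues of $iJ_\eta$, with multiplicity. Write $x=x_0+\sum_j x_j$, where $x_0\in\ker J_\eta$ and the $x_j$ lie in corresponding orthogonal invariant planes. On any $2$-step group, Mehler's formula (see, e.g., \cite[Proposition 4]{MM16}) states that, for $\re z>0$,
\begin{equation}\label{eq:mehler}
\begin{gathered}
\K_{e^{-zL}\chi(\U)}(x,u)=(2\pi)^{-m}\int\chi(\eta)\,h_z(\eta,x)\,e^{i\eta\cdot u}\,d\eta,\qquad h_z=a_z\,e^{-\Psi_z/4},\\
a_z=(4\pi z)^{-n/2}\prod_j\frac{zb_j}{\sinh zb_j},\qquad
\Psi_z=\frac{|x_0|^2}{z}+\sum_jb_j\coth(zb_j)\,|x_j|^2 .
\end{gathered}
\end{equation}
On the joint spectrum of $(L,\U)$ one has $\lambda\ge\sum_jb_j(\eta)\gtrsim|\eta|$.

For the rest of this section we assume (R). Then $b_j(\eta)\sim|\eta|$ for $j=1,\dots,r$. Hence the orthogonal projection $P_\eta$ onto $\ker J_\eta$ is a smooth function of $\eta\ne0$, homogeneous of degree $0$.

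Fix an even $\beta_0\in C_c^\infty(\R)$, nonincreasing on $[0,\infty[$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\beta(t)=\beta_0(t)-\beta_0(2t)$. Let $R\ge2$ and $T\ge1$ be powers of $2$, and put $M=T/R$. We shall only meet the spectrum of $L$ in $[0,4]$, so we assume $T\le C_0R$ for a suitable constant $C_0$. Implicit constants never depend on $R$, $T$, or the sector index $i$ introduced next.

For $T\ge2$, take a standard smooth partition of unity $\varphi_1,\dots,\varphi_N$ on the unit sphere of $\fz^*$, with $N\lesssim T^{m-1}$ and $\varphi_i\ge0$ adapted to the cap $\Sigma_i$ of radius $1/T$ about a point $\omega_i$. Set
\[
\chi_i(\eta)=\beta(|\eta|/M)\,\varphi_i(\eta/|\eta|),\qquad S_i=\{\rho\omega:0\le\rho\le2M,\ \omega\in\Sigma_i\}.
\]
For $T=1$, set $N=1$ and $\chi_1(\eta)=\beta_0(R|\eta|)$, let $S_1$ be the closed ball of radius $2M$, and choose any unit vector $\omega_1$. The $\chi_i$, taken for all $T\ge1$, form a partition of unity, and
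\[
\supp\chi_i\subseteq S_i,\qquad R^{-m}\lesssim|S_i|\lesssim M^m/N.
\]
Slightly larger cutoffs give functions $\tilde\chi_i$ equal to $1$ on $\supp\chi_i$, whose supports have bounded overlap. Both $\chi_i$ and $\tilde\chi_i$ are bump functions adapted to a box with sides $M,R^{-1},\dots,R^{-1}$. Therefore
\begin{equation}\label{eq:cut}
|\partial^\alpha\chi_i|^2+\sum_{i'}|\partial^\alpha\tilde\chi_{i'}|^2\lesssim_\alpha R^{2|\alpha|},\qquad\|\mathcal F^{-1}\tilde\chi_i\|_1\lesssim1 .
\end{equation}
For $\Lambda\ge1$, define the symmetric sets
\[
H_i(\Lambda)=\{(x,u):|x|\le\Lambda R,\ |J_{\omega_i}x|\le\Lambda R/T,\ |u|\le\Lambda^2R^2/T\}.
\]

\begin{lem}\label{lem:boxes}
We have $H_i(\Lambda)H_i(\Lambda)\subseteq H_i(C\Lambda)$, $|H_i(\Lambda)|=\Lambda^Q|H_i(1)|$, and
\[
\Big|\bigcup_iH_i(\Lambda)\Big|\lesssim(\Lambda R)^Q\,T^{-c-m}.
\]
\end{lem}

\begin{proof}
Let $x\in\ker J_\eta$, $\eta\ne0$. Differentiating $J_{\eta+t\eta'}P_{\eta+t\eta'}x=0$ at $t=0$ shows that $J_{\eta'}x$ lies in the range of $J_\eta$, which is $(\ker J_\eta)^\perp$. As $\eta'$ is arbitrary, $\ker J_\eta$ is abelian.

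If $(x,u)\in H_i(\Lambda)$, then $x$ is within $O(\Lambda R/T)$ of $\ker J_{\omega_i}$. So any two such points satisfy $|[x,x']|\lesssim\Lambda^2R^2/T$, which gives the inclusion. The identity follows by dilation. Finally, $\V$ lies in a real algebraic variety of codimension $c$. By \cite{Wo}, the points of the unit ball within $O(1/T)$ of such a variety form a set of measure $O(T^{-c})$. This gives the last bound.
\end{proof}

The next lemma avoids differentiating the individual eigenvalues $b_j$, which need not be smooth.

\begin{lem}\label{lem:deriv}
Let $z=1-it$ with $|t|\le R$, and let $\eta\in\supp\chi_i$. For some constant $c_0>0$ and all $\alpha$,
\[
|\partial_\eta^\alpha h_z(\eta,x)|\lesssim_\alpha(R/M)^{|\alpha|}\exp\big(-c_0(|x|^2/R^2+|J_\eta x|^2)\big).
\]
\end{lem}

\begin{proof}
For $0<b\lesssim1$ we have $|\sinh zb|^2=\sinh^2b+\sin^2tb$ and
\[
\re(b\coth zb)=\frac{b\sinh2b}{2|\sinh zb|^2}\sim\frac{b^2}{|\sinh zb|^2}.
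\]
Consequently
\begin{equation}\label{eq:eig}
b+|z|^{-1}+|b\coth zb|\lesssim\big(\re(b\coth zb)\big)^{1/2}\lesssim1 .
\end{equation}
In particular $\re\Psi_z\gtrsim|x|^2/|z|^2+|J_\eta x|^2$. Since $|z|\le2R$, it is enough to prove
\begin{equation}\label{eq:goal}
|\partial_\eta^\alpha a_z|\lesssim(R/M)^{|\alpha|}\quad\text{for all }\alpha,\qquad
|\partial^\alpha_\eta\Psi_z|\lesssim(R/M)^{|\alpha|}\re\Psi_z\quad\text{for }\alpha\ne0 .
\end{equation}

If $T=1$, then $\|zJ_\eta\|\le1$. The functions $w\coth w$ and $\log(w^{-1}\sinh w)$ are holomorphic for $|w|<\pi$. Applying them to $izJ_\eta$, we get $|\partial^\alpha a_z|\lesssim|z|^{|\alpha|}$ and $|\partial^\alpha\Psi_z|\lesssim|z|^{|\alpha|-1}|x|^2$. As $R/M=R^2$, this implies \eqref{eq:goal}.

Let now $T\ge2$. Put
\[
B_\eta=-J_\eta^2+M^2P_\eta,\qquad y=(I-P_\eta)x.
\]
The real symmetric matrix $B_\eta$ has eigenvalues $\sim M^2$. Moreover $\|\partial^\alpha B_\eta\|\lesssim M^{2-|\alpha|}$ and $|\partial^\alpha y|\lesssim M^{-|\alpha|}|x|$. Let $B_0$ be the value of $B_\eta$ at the point where we differentiate. Let $\mathcal B$ be the ball of complex symmetric matrices $B$ with $\|B-B_0\|<\epsilon_0M^2/R$, where $\epsilon_0$ is a small constant.

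The matrices $Z(B)=\sinh(z\sqrt B)/\sqrt B$ and $\cosh(z\sqrt B)$ are entire functions of $B$. Each eigenvalue of $B\in\mathcal B$ has the form $w^2$, with $|w-b|\lesssim\epsilon_0M/R$ for some real $b\sim M$. Hence $\re(zw)\ge b/2$ and $|w^{-1}\sinh zw|\gtrsim1$. So $1/\det Z(B)$ is holomorphic and bounded on $\mathcal B$. Since
\[
a_z(\eta)^2=(4\pi)^{-n}\Big(\frac{\sinh zM}{zM}\Big)^k\frac1{\det Z(B_\eta)},
\]
$a_z$ is locally a bounded holomorphic function on $\mathcal B$, evaluated at $B_\eta$. Cauchy's estimates and the chain rule give the first half of \eqref{eq:goal}.

Next, let $W(B)=\cosh(z\sqrt B)Z(B)^{-1}$, a symmetric matrix. We claim that $\re W(B)v\cdot v\ge0$ for all real $v$ and all $B\in\mathcal B$. The function $\phi(\sigma)=\sinh(\sigma z\sqrt B)\sinh(z\sqrt B)^{-1}v$ satisfies
\[
\phi''=z^2B\phi,\qquad\phi(0)=0,\qquad\phi(1)=v,\qquad\phi'(1)=zW(B)v.
\]
Integration by parts gives
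\[
W(B)v\cdot v=\int_0^1\big(z^{-1}|\phi'|^2+zB\phi\cdot\bar\phi\big)\,d\sigma .
\]
The real part is nonnegative, because $\re z=1$, $B_0\gtrsim M^2$ and $\|z(B-B_0)\|\le2\epsilon_0M^2$. This proves the claim.

A holomorphic function $f$ with nonnegative real part on a disc of radius $\rho$ about $0$ satisfies Carath\'eodory's inequality $|f^{(j)}(0)|\le2j!\,\rho^{-j}\re f(0)$ for $j\ge1$. Apply this to $W(B)v\cdot v$ on complex lines through $B_0$, polarize, and use the chain rule. With $\Gamma=(\re W(B_0))^{1/2}$, we obtain for real $v,v'$
\begin{equation}\label{eq:cara}
|\partial_\eta^\alpha W(B_\eta)v\cdot v'|\lesssim(R/M)^{|\alpha|}\,|\Gamma v|\,|\Gamma v'|,\qquad\alpha\neq0.
\end{equation}
By \eqref{eq:eig} we also have
\begin{equation}\label{eq:W0}
|(W(B_0)-z^{-1})v|\lesssim|\Gamma v|\lesssim|v| .
\end{equation}
Now $\Psi_z=|x|^2/z+(W(B_\eta)-z^{-1})y\cdot y$, and $Y=|\Gamma y|+|x|/R$ satisfies $Y^2\lesssim\re\Psi_z$. Furthermore
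\[
|\partial^\alpha y|\lesssim(R/M)^{|\alpha|}Y\quad\text{for }\alpha\ne0,\qquad|\Gamma\partial^\alpha y|\lesssim(R/M)^{|\alpha|}Y\quad\text{for all }\alpha.
\]
Expand $\partial^\alpha\Psi_z$ by Leibniz' rule. For the terms in which $W$ is differentiated, use \eqref{eq:cara}. In the other terms at least one factor $y$ is differentiated, and we apply \eqref{eq:W0} to the remaining factor. Each term is $O((R/M)^{|\alpha|}Y^2)$, which proves \eqref{eq:goal}.
\end{proof}

\begin{cor}\label{cor:loc}
For $z=1-it$ with $|t|\le R$, the kernel $\K$ of $e^{-zL}\chi_i(\U)$ satisfies $\|\K\|_\infty\lesssim1$, $\|\K\|_1\lesssim R^Q$ and, for all $\mu>0$,
\[
\int_{G\setminus H_i(\Lambda)}|\K|\lesssim_\mu R^Q\Lambda^{-\mu}.
\]
\end{cor}

\begin{proof}
On $\supp\chi_i$ we have $M|J_{\omega_i}x|\lesssim|J_\eta x|+|x|/R$. Also $R\lesssim R/M=R^2/T$. Integrate by parts in \eqref{eq:mehler}, using \eqref{eq:cut} and Lemma~\ref{lem:deriv}. This gives, for all $\mu$,
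\[
|\K(x,u)|\lesssim_\mu\big(1+|x|/R+M|J_{\omega_i}x|+T|u|/R^2\big)^{-\mu}.\qedhere
\]
\end{proof}

\section{Restriction estimates}\label{s:res}

For $\lambda\in[1/4,4]$ let $\Pi_\lambda=\one_{]\lambda,\lambda+1/R]}(L)$. All estimates below are uniform in $\lambda$. The first result does not need (R). It uses Tomas's $TT^*$ method, together with a decomposition near the singular times of the Schr\"odinger kernel; related decompositions appear in \cite{KR,MSe}.

\begin{prp}\label{prp:ST}
Let $G$ be any $2$-step stratified group, and let $S\subseteq\fz^*$ be compact and star-shaped about $0$. Put $D=\sup_{\eta\in S}\prod_j(1+Rb_j(\eta))$. Then
\begin{align}
\|\Pi_\lambda\one_S(\U)\|_{1\to2}^2&\lesssim R^{-1}|S|,\label{eq:planch}\\
\|\Pi_\lambda\one_S(\U)\|_{p\to2}^2&\lesssim R^{-1}(\log R)\,(D|S|)^{2\gamma}\qquad\text{for }\gamma=\frac1{n+1}.\label{eq:ST}
\end{align}
\end{prp}

\begin{proof}
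Let $\mathcal N_S(\lambda)=\|\K_{\one_{[0,\lambda]}(L)\one_S(\U)}\|_2^2$. By \eqref{eq:mehler},
\[
\mathcal N_S(\lambda)\le e^{2\lambda}\K_{e^{-2L}\one_S(\U)}(0)\lesssim e^{2\lambda}|S|.
\]
For $a\ge1$, homogeneity and the inclusion $a^{-1}S\subseteq S$ give
\begin{equation}\label{eq:mono}
\mathcal N_S(a\lambda)=a^{Q/2}\mathcal N_{a^{-1}S}(\lambda)\le a^{Q/2}\mathcal N_S(\lambda).
\end{equation}
The left side of \eqref{eq:planch} equals $\mathcal N_S(\lambda+1/R)-\mathcal N_S(\lambda)$, so \eqref{eq:planch} follows.

Choose $\phi\in C_c^\infty(\R)$, supported in $[-1,1]$, such that $\psi(\sigma)=\int\phi(t)e^{it\sigma}dt$ is nonnegative, and is at least $1$ on $[0,1]$. Put $\phi_1(t)=\phi(t/R)\beta_0(t)$, and $\phi_\tau(t)=\phi(t/R)\beta(t/\tau)$ for $\tau=2,4,\dots,R$. As operators on $L^2$,
\[
\Pi_\lambda\one_S(\U)\le\psi(R(L-\lambda))\one_S(\U)=\frac1R\sum_\tau A_\tau,\qquad A_\tau=\int\phi_\tau(t)e^{it(L-\lambda)}\one_S(\U)\,dt .
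\]
It suffices to show that $\|A_\tau\|_{p\to p'}\lesssim(D|S|)^{2\gamma}$ for each $\tau$.

The operator $A_1$ is $\one_S(\U)$ times a rapidly decreasing function of $L$, with uniform bounds. So $\|A_1\|_{2\to2}\lesssim1$, and $\|A_1\|_{1\to\infty}\lesssim|S|$ by \eqref{eq:mono}. Interpolation settles this case.

Let $\tau\ge2$. We treat $t>0$, the part $t<0$ being symmetric. For $l\ge0$, let $\Theta_l$ be the set of $\theta\in\fz^*$ for which
\[
2^{-l-1}<\min\big(\{1\}\cup\{|\sin b_j(\theta)|:b_j(\theta)\ge1\}\big)\le2^{-l}.
\]
The $b_j$ are homogeneous of degree $1$. Hence the $\Theta_l$ cover all but countably many points of each ray, and, for every $\theta$,
\begin{equation}\label{eq:ray}
|\{\sigma\in[0,1]:\sigma\theta\in\Theta_l\}|\lesssim2^{-l}.
\end{equation}
Define $A_{\tau,l}$ by inserting $\one_{\Theta_l}(t\U)$ in the integral over $t>0$. By \eqref{eq:ray},
\[
\|A_{\tau,l}\|_{2\to2}\lesssim2^{-l}\tau.
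\]
For $t\eta\in\Theta_l$ we may let $z\to-it$ in \eqref{eq:mehler}, by dominated convergence. The limit has the form
\[
h_{-it}(\eta,x)=(-4\pi it)^{-n/2}a(t\eta)\,e^{-i\Xi(t\eta,x)/t},\qquad a(\theta)=\prod_j\frac{b_j(\theta)}{\sin b_j(\theta)},
\]
with $\Xi$ real. Substitute $\theta=t\eta$. Up to a constant, $\K_{A_{\tau,l}}(x,u)$ equals
\[
\int_{\Theta_l\cap2\tau S}a(\theta)\int_0^\infty\phi_\tau(t)\,\one_S(\theta/t)\,t^{-m-n/2}\,e^{i(-\lambda t+\xi/t)}\,dt\,d\theta,\qquad\xi=\theta\cdot u-\Xi(\theta,x).
\]
Here $\xi$ does not depend on $t$. Since $S$ is star-shaped, $\one_S(\theta/t)$ restricts $t$ to an interval. If $|\xi|\le\tau^2/32$, the derivative of the phase is monotone and of size at least $1/8$ on $[\tau/2,2\tau]$. Otherwise the second derivative has size $\gtrsim1/\tau$. By van der Corput's lemma, the inner integral is $O(\tau^{-m-(n-1)/2})$ in both cases.

On the domain of integration $|a(\theta)|\lesssim2^{ln/2}D$. By \eqref{eq:ray} and polar coordinates, this domain has measure $\lesssim2^{-l}\tau^m|S|$. Therefore
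\[
\|A_{\tau,l}\|_{1\to\infty}\lesssim2^{l(n/2-1)}\tau^{-(n-1)/2}D|S| .
\]
Interpolation gives
\[
\|A_{\tau,l}\|_{p\to p'}\lesssim2^{l(n\gamma-1)}\tau^{1-(n+1)\gamma}(D|S|)^{2\gamma}=2^{-l\gamma}(D|S|)^{2\gamma},
\]
and we can sum over $l$.
\end{proof}

When $\kappa<1$ we also need an estimate without the factor $D$. It relies on a property of the Laguerre functions $\ell_j(\sigma)=e^{-\sigma/2}L_j(\sigma)$, $j\in\N$.

\begin{lem}\label{lem:lag}
For fixed $\psi\in C_c^\infty(]0,\infty[)$, the Fourier transform of $\psi\,\ell_j(a\,\cdot)$ has $L^1$ norm $O(\log(2+j))$, uniformly in $a\ge0$.
\end{lem}

\begin{proof}
We use the following classical facts. The $\ell_j$ are orthonormal on $]0,\infty[$, $|\ell_j|\le1$ there, and $\ell_j'=-\ell_j/2-\sum_{i<j}\ell_i$. The Laplace transform of $L_j$ is $(w-1)^jw^{-j-1}$.

The case $a=0$ is trivial. For $a>0$, by dilation, consider $f=\psi(\cdot/a)\ell_j$. Then
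\[
\|f\|_2\lesssim a^{1/2},\qquad\|f'\|_2\lesssim a^{-1/2}+(j+1)^{1/2}.
\]
If $a\le1/(j+1)$, then $\|\hat f\|_1^2\lesssim\|f\|_2\|f'\|_2\lesssim1$. Otherwise
\[
\int_{|\xi|>j+1}|\hat f|\lesssim(j+1)^{-1/2}\|f'\|_2\lesssim1.
\]
Moreover $\hat f$ is the convolution of a function of bounded $L^1$ norm with a function of modulus $|1/2+i\xi|^{-1}$. The integral of the latter over any interval of length $2(j+1)$ is $O(\log(2+j))$. This bounds the remaining integral.
\end{proof}

\begin{prp}\label{prp:noloss}
Assume (R). For $\gamma=1/(k+2)$,
\[
\|\Pi_\lambda\chi_i(\U)\|_{p\to2}^2\lesssim R^{-1}(\log R)^{r+2}|S_i|^{2\gamma}.
\]
\end{prp}

\begin{proof}
If $T=1$, then $D\sim1$ for $S=S_1$, and we interpolate between \eqref{eq:planch} and \eqref{eq:ST}. Let $T\ge2$ and $z=1-it$. We claim that, uniformly in $(x,u)$,
\begin{equation}\label{eq:time}
\int_\R|z|^{k/2}\,|\K_{e^{-zL}\chi_i(\U)}(x,u)|\,dt\lesssim|S_i|(\log R)^{r+1}.
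\end{equation}
The generating function of the Laguerre polynomials gives
\[
\frac{\exp(-b\coth(zb)|x_j|^2/4)}{\sinh zb}=2\sum_{l\ge0}e^{-z(2l+1)b}\,\ell_l(b|x_j|^2/2).
\]
Insert this in \eqref{eq:mehler} and write $\eta=M\rho\omega$ with $|\omega|=1$. The components $x_0,x_j$ depend only on $\omega$, and $|e^{-|x_0|^2/4z}|\le1$. For $\alpha\in\N^r$ put
\begin{gather*}
E_\alpha=M\sum_j(2\alpha_j+1)b_j(\omega)\sim M(1+|\alpha|),\\
w_\alpha(\rho)=\one_{\rho>0}\,\rho^{m-1+r}\beta(\rho)\,e^{-\rho E_\alpha}\prod_j\ell_{\alpha_j}\big(\rho Mb_j(\omega)|x_j|^2/2\big).
\end{gather*}
The left side of \eqref{eq:time} is at most a constant times
\[
M^{m+r}\int_{\Sigma_i}\sum_\alpha\int_\R|\widehat w_\alpha(-M\omega\cdot u-tE_\alpha)|\,dt\,d\omega
=M^{m+r}\int_{\Sigma_i}\sum_\alpha\frac{\|\widehat w_\alpha\|_1}{E_\alpha}\,d\omega .
\]
The $L^1$ norm of the Fourier transform is submultiplicative, so Lemma~\ref{lem:lag} gives $\|\widehat w_\alpha\|_1\lesssim e^{-E_\alpha/4}\log^r(2+|\alpha|)$. The sum over $\alpha$ is thus $O(M^{-r}\log^{r+1}R)$. Since $|S_i|\sim M^m|\Sigma_i|$, this proves \eqref{eq:time}.

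With $\psi$ and $\phi_\tau$ as in the proof of Proposition~\ref{prp:ST},
\[
\Pi_\lambda\chi_i(\U)^2\lesssim e^{-L}\psi(R(L-\lambda))\chi_i(\U)=\frac1R\sum_\tau\int\phi_\tau(t)e^{-it\lambda}e^{-zL}\chi_i(\U)\,dt .
\]
On $\supp\phi_\tau$ we have $|z|\sim\tau$. So the integral with index $\tau$ has $L^2\to L^2$ norm $O(\tau)$, and $L^1\to L^\infty$ norm $O(\tau^{-k/2}|S_i|\log^{r+1}R)$ by \eqref{eq:time}. After interpolation the power of $\tau$ is $1-(k+2)\gamma=0$. There are $O(\log R)$ values of $\tau$.
\end{proof}

\begin{cor}\label{cor:res}
Assume (R). Let $F$ be smooth and supported in $]1/4,4[$, with $\|F\|_2+R^{-1}\|F'\|_2\lesssim1$. For $p=p_*$ and all $\epsilon>0$,
\[
\|F(L)\chi_i(\U)\|_{2\to p'}\lesssim_\epsilon R^\epsilon\,(T^{\kappa r}|S_i|)^\gamma .
\]
\end{cor}

\begin{proof}
For $S=S_i$ we have $D\lesssim T^r$. Let $\vartheta=\kappa(n+1)/(\nu+1)$. By \eqref{eq:par},
\[
\gamma=\frac1{\nu+1}=\frac\vartheta{n+1}+\frac{1-\vartheta}{k+2},\qquad\frac\vartheta{n+1}=\kappa\gamma .
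\]
Interpolating \eqref{eq:ST} with Proposition~\ref{prp:noloss}, we get
\[
\|\Pi_\lambda\chi_i(\U)\|_{p\to2}^2\lesssim R^{-1+2\epsilon}(T^{\kappa r}|S_i|)^{2\gamma}.
\]
Cover $\supp F$ by disjoint intervals $I=\,]\lambda,\lambda+1/R]$. Then
\[
R^{-1}\sum_I\sup_I|F|^2\lesssim\|F\|_2^2+R^{-2}\|F'\|_2^2\lesssim1.
\]
The result follows by orthogonality and duality.
\end{proof}

\section{From $L^2$ to $L^p$}\label{s:sum}

The next lemma holds on any $2$-step stratified group. Its first step is a local form of the classical square function estimate for equal cubes (cf.\ \cite{RdF}). Its second step is a weighted form of the Fefferman--Stein argument. Let $\mathcal C=\{0\}\times[-R/2,R/2]^m\subseteq G$.

\begin{lem}\label{lem:sum}
Let $2<q<\infty$ and $\gamma=1/2-1/q$. Let $\tilde\chi_1,\dots,\tilde\chi_N$ satisfy the bounds in \eqref{eq:cut}. Let $H_1,\dots,H_N\subseteq G$ be compact symmetric sets of positive measure, with $\mathcal C\subseteq H_i$ and $|H_i^3|\lesssim|H_i|$, and let $\Omega\supseteq\bigcup_iH_i^5$. Suppose that $\Op_i$ are left-invariant operators with $\supp\K_{\Op_i}\subseteq H_i$ and $\|\Op_i\|_{2\to q}\le A$. Then
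\[
\Big\|\sum_i\tilde\chi_i(\U)\,\Op_i\,\tilde\chi_i(\U)\Big\|_{q\to q}\lesssim(N|\Omega|)^\gamma A .
\]
\end{lem}

\begin{proof}
For $a\in\{2,q\}$, define the central averages
\[
[f]_a(g)=\Big(R^{-m}\int_{\mathcal C}|f(gu)|^a\,du\Big)^{1/a}.
\]

\emph{Step 1.} We show that
\begin{align}
\Big\|\sum_i\tilde\chi_i(\U)f_i\Big\|_q&\lesssim N^\gamma\Big\|\Big(\sum_i[f_i]_q^2\Big)^{1/2}\Big\|_q,\label{eq:syn}\\
\Big\|\Big(\sum_i[\tilde\chi_i(\U)f]_2^2\Big)^{1/2}\Big\|_q&\lesssim\|f\|_q .\label{eq:ana}
\end{align}
By dilation we may take $R=1$. Let $\varpi(u)=(1+|u|^2)^{-\mu}$ on $\R^m$, with an integer $\mu\ge mq$. By \eqref{eq:cut}, the maps $f\mapsto(\tilde\chi_if)_i$ and $(f_i)_i\mapsto\sum_i\tilde\chi_if_i$ are bounded between $W_2^\mu$ and $\ell^2(W_2^\mu)$. By duality the same holds for $W_2^{-\mu}$. Taking Fourier transforms, we get, for functions on $\R^m$,
\begin{gather*}
\sum_i\|\tilde\chi_i(\U)f\|_{L^2(\varpi)}^2\lesssim\|f\|^2_{L^2(\varpi)},\\
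\Big\|\sum_i\tilde\chi_i(\U)f_i\Big\|_{L^2(\varpi)}^2\lesssim\sum_i\|f_i\|_{L^2(\varpi)}^2 .
\end{gather*}
Apply the first inequality to $u\mapsto f(gu)$ and take the $L^{q/2}$ norm in $g$. This gives \eqref{eq:ana}.

By \eqref{eq:cut} we also have $\|\sum_i\tilde\chi_i(\U)f_i\|_\infty^2\lesssim N\sum_i\|f_i\|_\infty^2$. Interpolation with the second inequality yields
\[
\Big\|\sum_i\tilde\chi_i(\U)f_i\Big\|_{L^q(\varpi)}\lesssim N^\gamma\Big(\sum_i\|f_i\|_{L^q(\varpi)}^2\Big)^{1/2}.
\]
Apply this to $u\mapsto f_i(gu)$ and take the $L^q$ norm in $g$. Since
\[
\|f_i(g\,\cdot)\|_{L^q(\varpi)}\lesssim\sum_{j\in\Z^m}(1+|j|)^{-2m}\,[f_i]_q\big(g\,(0,j)\big),
\]
Minkowski's inequality gives \eqref{eq:syn}.

\emph{Step 2.} Let $\sigma=1/(2\gamma)$ be the exponent dual to $q/2$, and let $0\le w\in L^\sigma(G)$. Put
\[
v(g)=\|w\|_{L^\sigma(g\Omega)},\qquad\text{so that}\qquad\|v\|_\sigma=|\Omega|^{2\gamma}\|w\|_\sigma.
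\]
We claim that, for every $i$,
\begin{equation}\label{eq:weight}
\int_Gw\,[\Op_if]_q^2\lesssim A^2\int_Gv\,[f]_2^2 .
\end{equation}
Write $H=H_i$. The values of $\Op_if$ on $gH^2$ depend only on those of $f$ on $gH^3$. By H\"older's inequality and $\mathcal C\subseteq H$,
\[
\int_{gH}w\,[\Op_if]_q^2\le\|w\|_{L^\sigma(gH)}\|\Op_if\|_{L^q(gH^2)}^2\le A^2\|w\|_{L^\sigma(gH)}\int_{gH^3}|f|^2 .
\]
Integrating in $g$ and using the symmetry of $H$, we obtain
\[
|H|\int_Gw\,[\Op_if]_q^2\le A^2|H^3|\int_G|f(g)|^2\,\|w\|_{L^\sigma(gH^4)}\,dg .
\]
In the last integral replace $g$ by $gu$ and average over $u\in\mathcal C$. Since $uH^4\subseteq\Omega$, this proves \eqref{eq:weight}.

The weight $v$ does not depend on $i$. Summing \eqref{eq:weight} and taking the supremum over $\|w\|_\sigma=1$, we get
\[
\Big\|\Big(\sum_i[\Op_if_i]_q^2\Big)^{1/2}\Big\|_q\lesssim A|\Omega|^\gamma\Big\|\Big(\sum_i[f_i]_2^2\Big)^{1/2}\Big\|_q .
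\]
Take $f_i=\tilde\chi_i(\U)f$, and combine this with \eqref{eq:syn} and \eqref{eq:ana}.
\end{proof}

We now have everything needed for the main estimate.

\begin{proof}[Proof of Proposition~\ref{prp:main}]
Decompose $e^\lambda F(\lambda)=\sum_RF^\flat_R(\lambda)$ dyadically on the Fourier side, with $R=2,4,\dots$, so that
\[
\supp\widehat{F^\flat_R}\subseteq[-R,R],\qquad\|F^\flat_R\|_2\lesssim R^{-s}\|F\|_{W_2^s}.
\]
Take $\psi\in C_c^\infty(]1/4,4[)$ equal to $1$ on $[1/2,2]$. Then $F=\sum_RF_R$, where $F_R(\lambda)=\psi(\lambda)e^{-\lambda}F_R^\flat(\lambda)$. For fixed $R$, the operator $F_R(L)$ is a sum over $O(\log R)$ values of $T\le C_0R$ of the operators
\[
\Op=\sum_{i=1}^NF_R(L)\chi_i(\U).
\]
It is therefore enough to prove, when $\|F_R^\flat\|_2=1$, that
\begin{equation}\label{eq:final}
\|\Op\|_{p\to p}\lesssim_\epsilon R^{d\gamma+C\epsilon}\qquad\text{for all }\epsilon>0.
\end{equation}
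By the Riesz--Thorin theorem we need only consider $p=1$ and $p=p_*$. Note that $\|F_R\|_2+R^{-1}\|F_R'\|_2\lesssim1$.

Let $H_i=H_i(C_1R^\epsilon)$, with a constant $C_1$ so large that $\mathcal C\subseteq H_i$. This is possible because $T\le C_0R$. By Lemma~\ref{lem:boxes}, $|H_i^3|\lesssim|H_i|$, and $\Omega=\bigcup_iH_i^5$ satisfies
\begin{equation}\label{eq:Omega}
M^m|\Omega|\lesssim R^{d+Q\epsilon}\,T^{-c}.
\end{equation}
Let $\K_i$ be the kernel of
\[
F_R(L)\chi_i(\U)=\frac1{2\pi}\int_{-R}^R\widehat{F_R^\flat}(t)\,\psi(L)\,e^{-(1-it)L}\chi_i(\U)\,dt .
\]
The kernel of $\psi(L)$ is a Schwartz function, and $H_i(\Lambda)$ contains a ball of radius $\sim\Lambda$ about the identity. So Corollary~\ref{cor:loc} and Lemma~\ref{lem:boxes} give $\|\K_i\|_\infty\lesssim R^{1/2}$ and, for all $\mu>0$,
\begin{equation}\label{eq:tail}
\|\K_i\|_{L^1(G\setminus H_i)}+\|\K_i\|_{L^2(G\setminus H_i)}\lesssim_{\mu,\epsilon}R^{-\mu}.
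\end{equation}

Let $p=1$. Apply \eqref{eq:planch} with $S$ the ball of radius $2M$, and sum over intervals as in Corollary~\ref{cor:res}. This gives $\|\K_\Op\|_2^2\lesssim M^m$. By the Cauchy--Schwarz inequality, \eqref{eq:Omega} and \eqref{eq:tail},
\[
\|\K_\Op\|_1\lesssim(M^m|\Omega|)^{1/2}+NR^{-\mu}\lesssim R^{d/2+Q\epsilon/2}.
\]

Let $p=p_*$ and $q=p'$. Since $\Op^*$ has the same form as $\Op$, we may estimate $\|\Op\|_{q\to q}$ instead. Let $\Op_i$ be the operator with kernel $\K_i\one_{H_i}$. As $\chi_i=\tilde\chi_i\chi_i\tilde\chi_i$, \eqref{eq:cut} and \eqref{eq:tail} show that $\Op$ differs from $\sum_i\tilde\chi_i(\U)\Op_i\tilde\chi_i(\U)$ by an operator of norm $O(NR^{-\mu})$ on $L^q$. By Corollary~\ref{cor:res}, \eqref{eq:tail} and Young's inequality,
\[
\|\Op_i\|_{2\to q}\lesssim R^\epsilon(T^{\kappa r}M^m/N)^\gamma .
\]
Lemma~\ref{lem:sum} and \eqref{eq:Omega} now give
\[
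\|\Op\|_{q\to q}\lesssim R^\epsilon\big(T^{\kappa r}M^m|\Omega|\big)^\gamma+NR^{-\mu}\lesssim R^{d\gamma+C\epsilon}\,T^{(\kappa r-c)\gamma}+1 .
\]
Since $\kappa r\le c$, this is \eqref{eq:final}.
\end{proof}

\section{Remarks on the exponent and direct products}\label{s:last}

Two simple conditions guarantee the Stein--Tomas exponent of the first layer.

\begin{prp}\label{prp:c}
Assume (R). If $\V$ is contained in an abelian subspace of $\fv$, or if $m\le r+1$, then $c\ge r$, and so $p_*=2(n+1)/(n+3)$.
\end{prp}

\begin{proof}
An abelian subspace is isotropic for a skew form of rank $2r$, so its dimension is at most $n-r$. In general $\V$ is the image of a vector bundle of rank $k$ over the unit sphere of $\fz^*$. Thus $\dim\V\le k+m-1$, that is, $c\ge2r-m+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HR}]
On $\Heis_{r,m}$, for $\eta\ne0$ and any inner product, $\ker J_\eta=\{(X,0):\eta^{\mathsf T}X=0\}$. This has codimension $2r$ and lies in the abelian subspace $\R^{m\times r}\times\{0\}$. Apply Proposition~\ref{prp:c} and Theorem~\ref{thm:main}.
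\end{proof}

Here are some other examples.
\begin{itemize}
\item On $N_{3,2}$ we have $k=1$ and $c=0$, so $p_*=6/5$. On its complexification $k=2$ and $c=0$, so $p_*=4/3$.
\item For $r\ge2$ copies of $N_{3,2}$ with their centres identified, $n=3r$ and $m=3\le r+1$. Thus $p_*=2-4/(3r+3)$, whereas the range in \cite{N3} ends at $2-8/(r+7)$.
\item M\'etivier groups have $k=0$, so $p_*=2(n+1)/(n+3)$. This exceeds the exponents in \cite{N1,N2,MNSS}.
\end{itemize}

A direct product of nonabelian groups does not satisfy (R), but the proof applies to it. This extends the product theorem of \cite{M15}.

\begin{thm}
Let $G=G_1\times\dots\times G_l$, where each $G_j$ satisfies (R), and let $L$ be the sum of arbitrary homogeneous sublaplacians on the factors. Let $n$ and $k$ be the sums of the corresponding numbers for the factors, let $\kappa=\min_j\kappa_j$, and define $\nu$ and $p_*$ by \eqref{eq:par}. Then the conclusions of Theorem~\ref{thm:main} hold, with $d=\dim G$.
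\end{thm}

Abelian factors are covered too, since multiplying $G_1$ by a Euclidean space preserves (R), $r_1$ and $c_1$.

\begin{proof}
Choose a parameter $T_j$ and a sector in each factor, with the same $R$ throughout. Take tensor products of the cutoffs, and Cartesian products of the sets $S_i$ and $H_i(\Lambda)$. There are $O(\log^lR)$ choices of $(T_1,\dots,T_l)$.

The bounds \eqref{eq:cut} and the first two assertions of Lemma~\ref{lem:boxes} pass to products. So does Corollary~\ref{cor:loc}, because the kernel of $e^{-zL}\chi_i(\U)$ is a tensor product. The product of the sets $S_i$ is star-shaped, and Proposition~\ref{prp:ST} applies to it with $D\lesssim\prod_jT_j^{r_j}$.

Proposition~\ref{prp:noloss} also remains valid. If all $T_j=1$, then $D\sim1$, as before. Otherwise use \eqref{eq:time} in one factor with $T_j\ge2$. In each other factor use the bound $|h_z|\lesssim|z|^{-k_j/2}$, which follows from $|\sinh zb|\ge b$. This gives \eqref{eq:time} on $G$.

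Hence Corollary~\ref{cor:res} holds with $\prod_jT_j^{\kappa r_j}$ in place of $T^{\kappa r}$. Likewise \eqref{eq:Omega} holds with $\prod_jM_j^{m_j}$ and $\prod_jT_j^{-c_j}$ in place of $M^m$ and $T^{-c}$. Since $\kappa r_j\le c_j$ for every $j$, the proof of Proposition~\ref{prp:main} goes through, and Lemma~\ref{lem:scales} concludes the argument.
\end{proof}

The order of smoothness in these theorems is sharp, but two questions about the range of $p$ are not settled here. When $c<r$, as on $N_{3,2}$, the gain in \eqref{eq:Omega} does not compensate the whole loss in \eqref{eq:ST}, and we do not reach $2(n+1)/(n+3)$. When $c\ge r$, our method stops at that exponent, and we do not determine how far beyond it the condition $s>d(1/p-1/2)$ remains sufficient.

\end{document}
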